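\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\SSS}{{\sf S}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\bG}{\overline{G}}
\newcommand{\XC}{\mathcal{X}}

\begin{document}
\title[A theorem of Guralnick and Tiep]
{A theorem of Guralnick and Tiep on finite linear groups, and minimal
degrees of permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Answering a question of Koll\'ar and Larsen, Guralnick and Tiep bounded the
dimension of a finite irreducible linear group in terms of the deviation of its
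generators, outside two families of exceptions. We give a short proof of their
theorem, with a better bound. By averaging commutators we reduce it to the
theorem of Liebeck and Saxl on minimal degrees of primitive permutation groups.
The same averaging proves the latter theorem, with a weaker constant, without
the classification of finite simple groups. As a result, the classification is
needed in only finitely many dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite irreducible subgroup of $GL(V)$, where $V=\CC^d$. We may
assume that $G$ lies in the unitary group $GU(V)$. If $G$ is generated by complex
reflections and $d$ is large, then $G$ is monomial or a symmetric group. In their
work on quotients of Calabi--Yau varieties, Koll\'ar and Larsen \cite{KL} were led
to ask what remains true when the generators are merely close to scalars.
Guralnick and Tiep \cite{GT} measure this closeness by the {\it deviation}
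$d_2(g)$ of $g\in GU(V)$. We write $\ell(g)$ for its square:
$$\ell(g):=d_2(g)^2=2\left(\dim(V)-|\Tr(g)|\right).$$
Unitary scalars do not affect $\ell$, so it is a class function on $G/Z(G)$, and
generation of $G$ up to scalars amounts to generation of $G/Z(G)$.

Our main purpose is to give a short proof of the following result.

\begin{theorem}\label{main}
{\sl Let $C\geq 4$, and let $G<GL(V)$ be a finite irreducible group which is
generated by $Z(G)$ and elements $g$ with $d_2(g)^2\leq C$. Then at least one of
the following is true.

{\rm (i)} $\dim(V)\leq\max\{C^2/16,\,30C\}$.

{\rm (ii)} For $n=\dim(V)+1$, the group $G$ has a subgroup $Z(G)\times\AAA_n$ of
index at most $2$, and $V$ is the deleted permutation module of $\AAA_n$.

{\rm (iii)} $V=V_1\oplus\ldots\oplus V_m$, where $\dim(V_i)\leq C/4$ and $G$
permutes the summands as $\AAA_m$ or $\SSS_m$.}
\end{theorem}

With the larger bound $\max\{4C^2/63,\,40C\}$ in (i), this is
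\cite[Theorem 1.1]{GT}. The term $C^2/16$ is optimal: it is attained by
$\SSS_m\times\SSS_m$ on $\CC^{m-1}\otimes\CC^{m-1}$, with $C=4(m-1)$, see
\cite[Example 4.2]{GT}. We do not treat the further results of \cite{GT} on
elements of age at most $1$.

The proof in \cite{GT}, the only one we know, divides the primitive groups into
tensor decomposable, tensor induced, extraspecial and almost quasi-simple ones.
It uses the character ratio bounds of Gluck and of Gluck and Magaard for
quasi-simple groups. It also uses a lower bound for deviations,
\cite[Theorem 1.3]{GT}, which is proved by going through the finite simple groups
with the help of character tables and machine computation. The imprimitive groups
are handled by the work of Liebeck and Saxl \cite{LS} on minimal degrees.

We show that the last of these tools makes the others unnecessary. Let $x$ be a
non-identity element of least deviation in a normal subgroup of $G/Z(G)$. Schur's
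Lemma then implies that any $g\in G$, acting by conjugation, moves at most a
proportion $4\ell(g)/d$ of the conjugates of $x$ (Corollary \ref{class}). So a
linear group with generators of small deviation always has a permutation action
in which they move few points. This leads directly to the alternating groups, for
which two classical facts, due to Schur and to Rasala, suffice. No other simple
group is examined.

The theorem of Liebeck and Saxl depends on the classification of finite simple
groups. Our second result shows that this dependence concerns only a numerical
constant. Call a permutation group $H$ a {\it Cameron group} of type $(n,k,r)$,
where $n\geq5$, $1\leq k\leq n/2$ and $r\geq1$, if
$\AAA_n^r\leq H\leq\SSS_n\wr\SSS_r$, acting on the $r$-tuples of $k$-subsets of
$\{1,\ldots,n\}$.

\begin{theorem}\label{free}
{\sl Let $H$ be a primitive permutation group on a finite set $\Omega$. If some
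non-identity element of $H$ moves fewer than $10^{-6}|\Omega|$ points, then $H$ is
a Cameron group.}
\end{theorem}

Liebeck and Saxl have $1/3$ in place of $10^{-6}$, but our proof does not use the
classification. We know of no earlier classification-free proof with a bound
linear in $|\Omega|$. Such bounds were obtained by Bochert \cite{Bo} for doubly
transitive groups, by Babai \cite{Ba2} in rank $3$, and by Kivva \cite{Ki} in rank
$4$. For arbitrary rank, see Babai \cite{Ba1} and Sun and Wilmes \cite{SW}.

\begin{corol}\label{large}
{\sl If $\dim(V)\geq10^{15}$ or $C\geq10^8$, then Theorem {\rm\ref{main}} can be
proved without the classification of finite simple groups.}
\end{corol}

In the remaining range our proof does rely on \cite{LS}. Theorem \ref{main} is
proved in \S\S2 and 3, and \S4 is needed only for Theorem \ref{free} and
Corollary \ref{large}.

Several of our ideas have earlier sources. Taking commutators with an element
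nearest to the identity is the method of Bieberbach and Frobenius for Jordan's
theorem (see \cite{Mu} for a recent account), and averaging over conjugates is
Bochert's method for permutation groups. Corollary \ref{class} combines the two.
Fixed point ratios are applied to commuting probabilities in \cite{BGMN}. From
\cite{GT} we take the inequality $\ell([x,g])\leq4\ell(g)$, the outline of the
imprimitive case, and the use of Rasala's theorem. Bounding a dimension through
generation by conjugates is a standard device, cf.\ \cite{GS}. The construction
of cliques in \S4 is a form of the claw and clique argument, cf.\ \cite{Me}, which
is also used in \cite{SW} and \cite{Ki}.

\section{Preliminaries}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, and permutations act on the right.
For $A\in\End(V)$ let $\|A\|^2=\Tr(A^*A)$. This norm is invariant under
multiplication by unitary operators on either side.

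\subsection{Deviations of commutators}
If $g\in GU(V)$ and $|\lambda|=1$, then
$\|g-\lambda\|^2=2d-2\RE(\bar\lambda\Tr(g))$. Hence
$$\ell(g)=\min_{|\lambda|=1}\|g-\lambda\|^2.$$
In particular, $\ell(g)>0$ unless $g$ is scalar.

\begin{lemma}\label{comm}
{\sl For $x,g\in GU(V)$ we have
$$\ell([x,g])\leq\|[x,g]-1\|^2=\|xg-gx\|^2\leq4\ell(g).$$
If $x^3=1$, the factor $4$ can be replaced by $3$.}
\end{lemma}

\begin{proof}
Only the last inequality needs proof. Choose $A=g-\lambda$ with
$\|A\|^2=\ell(g)$. In an orthonormal eigenbasis of $x$, with eigenvalues $\xi_i$,
the matrix $xg-gx=xA-Ax$ has entries $(\xi_i-\xi_j)A_{ij}$. Now
$|\xi_i-\xi_j|^2$ is at most $4$, and at most $3$ if $x^3=1$.
\end{proof}

\begin{lemma}\label{average}
{\sl Let $G<GU(V)$ be finite and irreducible, and let $A,B\in\End(V)$. Then
$$\frac1{|G|}\sum_{h\in G}\|AB^h-B^hA\|^2\leq\frac{4\|A\|^2\|B\|^2}{d}.$$}
\end{lemma}

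\begin{proof}
By Schur's Lemma, the mean of $(BB^*)^h$ over $h\in G$ is the scalar $\|B\|^2/d$.
So the mean of $\|AB^h\|^2=\Tr(A^*A(BB^*)^h)$ is $\|A\|^2\|B\|^2/d$, and
similarly for $\|B^hA\|^2$. Now use $\|P-Q\|^2\leq2\|P\|^2+2\|Q\|^2$.
\end{proof}

\begin{corol}\label{class}
{\sl Let $G<GU(V)$ be finite and irreducible, and let $T\neq1$ be a normal
subgroup of $\bG=G/Z(G)$. Then $T\setminus\{1\}$ contains a conjugacy class $X$ of
$\bG$ such that each $g\in\bG$ commutes with all but at most a proportion
$4\ell(g)/d$ of the elements of $X$.}
\end{corol}

\begin{proof}
Let $X$ be the class of an element $x\in T\setminus\{1\}$ with $\ell(x)$ minimal.
Lift $g$ and $x$ to $G$, and choose $A=g-\lambda$ and $B=x-\lambda'$ with
$\|A\|^2=\ell(g)$ and $\|B\|^2=\ell(x)$. If $x^h$ and $g$ do not commute in $\bG$,
their commutator lies in $T\setminus\{1\}$, and so
$$\|AB^h-B^hA\|^2=\|x^hg-gx^h\|^2\geq\ell([x^h,g])\geq\ell(x)>0.$$
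By Lemma \ref{average}, the mean of the left side over all $h\in G$ is at most
$4\ell(g)\ell(x)/d$.
\end{proof}

\subsection{Permutations moving few points}

\begin{theorem}\label{ls} {\rm \cite[Theorem 2]{LS}}
{\sl A primitive permutation group on a finite set $\Omega$, in which some
non-identity element moves fewer than $|\Omega|/3$ points, is a Cameron group.}
\end{theorem}

\begin{lemma}\label{cameron}
{\sl Let $H$ be a Cameron group of type $(n,k,r)$ on $\Omega$, and let $h\in H$
move exactly $s$ points, where $0<s<|\Omega|/4$. Then $n\geq9$, and the following
hold.

{\rm (i)} If $(k,r)\neq(1,1)$, then $|\Omega|\leq s^2/4$.

{\rm (ii)} If $r=1$, then $h$ fixes at least three of the $n$ letters.}
\end{lemma}

\begin{proof}
Put $M=\binom nk$, so that $|\Omega|=M^r$. An element which permutes the $r$
coordinates nontrivially fixes at most $|\Omega|/M$ points. Hence $h\in\SSS_n^r$.
Some component of $h$ sends a letter $a$ to a letter $b\neq a$, and so moves every
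$k$-subset containing exactly one of $a,b$. Thus
\begin{equation}\label{moved}
 s\geq2\binom{n-2}{k-1}M^{r-1}=\frac{2k(n-k)}{n(n-1)}\,|\Omega|
 \geq\frac{2|\Omega|}n,
\end{equation}
and $n\geq9$.

(i) If $r\geq2$, then $s\geq2M^{r-1}\geq2|\Omega|^{1/2}$. If $k\geq2$, then
(\ref{moved}) gives
$$s^2\geq2(n-2)\cdot\frac{4(n-2)}{n(n-1)}\,|\Omega|\geq4|\Omega|.$$

(ii) Let $h$ fix $f$ letters. Choose a random $k$-subset by first choosing a
$(k-1)$-subset $R$ and then a letter $a\notin R$. For $R\cup\{a\}$ to be
$h$-invariant, $a$ must be a fixed letter if $R^h=R$, and must be the only element
of $R^h\setminus R$ otherwise. Hence $3/4<\max\{f,1\}/(n-k+1)$. As $n-k+1\geq6$,
the claim follows.
\end{proof}

\subsection{Alternating groups}
Let $n\geq9$. Recall that $\Aut(\AAA_n)=\SSS_n$, and that a transitive subgroup of
$\SSS_n$ generated by $3$-cycles equals $\AAA_n$. In particular, $\AAA_n$ is
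generated by $\lfloor n/2\rfloor$ suitable $3$-cycles. If $\sigma\in\SSS_n$ moves
$a$ and fixes two letters $b,c$, then
\begin{equation}\label{three}
 [(a,b,c),\sigma]=(a,a^\sigma,b).
\end{equation}
We also need two classical results, neither of which uses the classification.

\begin{theorem}\label{alt}
{\sl {\rm (i) (Schur \cite{Sc})} For $n\geq8$, a perfect central extension of
$\AAA_n$ is either $\AAA_n$ or the double cover $2\AAA_n$. In the latter, the
commutator of lifts of $(1,2)(3,4)$ and $(1,3)(2,4)$ is the central involution.

{\rm (ii) (Rasala \cite{Ra})} For $n\geq15$, an irreducible character of $\SSS_n$
of degree less than $n(n-1)(n-5)/6$ is, up to multiplication by the sign
character, labeled by one of the partitions $(n)$, $(n-1,1)$, $(n-2,2)$,
$(n-2,1^2)$.}
\end{theorem}

These characters remain irreducible on $\AAA_n$. On a permutation with $f$ fixed
letters and $c$ cycles of length $2$, the last three take the values
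\begin{equation}\label{values}
 f-1,\qquad\frac{f(f-3)}2+c,\qquad\frac{(f-1)(f-2)}2-c,
\end{equation}
respectively, see \cite[Exercise 4.15]{FH}.

\section{Proof of Theorem \ref{main}}

Put $Z=Z(G)$, $\bG=G/Z$ and $\XC=\{g\in G\mid\ell(g)\leq C\}$, so that
$G=\langle Z,\XC\rangle$. We assume that conclusion (i) fails, that is,
\begin{equation*}\tag{$\star$}
 d>30C\qquad\mbox{and}\qquad d>C^2/16.
\end{equation*}

\subsection{Imprimitive groups}\label{impr}
Suppose that $G$ permutes the summands of a decomposition
$V=V_1\oplus\ldots\oplus V_m$, with $m>1$ as small as possible. Then $G$ acts
primitively on the summands, which have a common dimension $e$. Some $g\in\XC$
moves $s\geq2$ of them. As $|\Tr(g)|\leq(m-s)e$, we have $2se\leq C$. Hence
$e\leq C/4$ and $s/m\leq C/(2d)<1/4$. By Theorem \ref{ls}, $G$ induces a Cameron
group on the summands, of type $(n,k,r)$ say. If $(k,r)\neq(1,1)$, then Lemma
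\ref{cameron}(i) gives $d=me\leq s^2e/4\leq C^2/16$, contrary to $(\star)$. So
$k=r=1$, and conclusion (iii) holds.

From now on $G$ is primitive. By Clifford's theorem, $V$ is homogeneous for every
normal subgroup of $G$. In particular, abelian normal subgroups of $G$ lie in $Z$.

\subsection{Reduction to alternating groups}\label{red}
Let $T$ be any minimal normal subgroup of $\bG$, and let $N$ be its inverse image
in $G$. By Lemma \ref{comm}, for $y\in G$ and $g\in\XC$ we have
$\ell([y,g])\leq4C<2d$. Thus
\begin{equation}\label{nonzero}
 \Tr(g)\neq0\quad\mbox{and}\quad\Tr([y,g])\neq0\qquad(y\in G,\ g\in\XC).
\end{equation}

\begin{lemma}\label{simple}
{\sl $T$ is a non-abelian simple group.}
\end{lemma}

\begin{proof}
Suppose that $T$ is abelian. As $Z(N)=Z$, each element of $N\setminus Z$ is
conjugate to a scalar multiple of itself other than itself, and so has trace $0$.
For $y\in N$ and $g\in\XC$, (\ref{nonzero}) now shows that $[y,g]$ is a scalar.
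This scalar is $1$, because $\Tr(g^y)=\Tr(g)\neq0$. Hence $N\leq Z$, a
contradiction.

So $T=T_1\times\ldots\times T_r$, with non-abelian simple factors which $G$
permutes transitively. Let $N_i$ be the inverse image of $T_i$. For $i\neq j$, the
commutator map $T_i\times T_j\to Z$ is bimultiplicative, hence trivial. So $V|_N$
is a multiple of a tensor product $W_1\otimes\ldots\otimes W_r$, where $W_i$ is an
irreducible $N_i$-module of dimension greater than $1$. If $r>1$, we may assume
that $N_1^g=N_2$ for some $g\in\XC$. By Burnside's theorem on zeros of characters,
some $y\in N_1$ has trace $0$ on $W_1$. Then $[y,g]=y^{-1}y^g$ has trace $0$ on
$V$, contrary to (\ref{nonzero}).
\end{proof}

Since $T$ is not central in $\bG$, we can fix $g\in\XC$ inducing an automorphism
$\sigma\neq1$ of $T$.

\begin{lemma}\label{isalt}
{\sl $T\cong\AAA_n$ with $n\geq9$, and $\sigma\in\SSS_n$ fixes at least three
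letters.}
\end{lemma}

\begin{proof}
The set $X$ of Corollary \ref{class} is a union of nontrivial conjugacy classes of
$T$. So $\sigma$ moves at most a proportion $4C/d<1/4$ of the elements of one such
class $Y$. In particular $Y^\sigma=Y$, and $H=\langle T,\sigma\rangle\leq\Aut(T)$
acts on $Y$. Let $\Omega$ be an $H$-invariant partition of $Y$ with $|\Omega|>1$
as small as possible. Then $H$ is primitive on $\Omega$. It is also faithful,
since its only minimal normal subgroup $T$ is transitive. A block moved by
$\sigma$ consists of moved points, so $\sigma$ moves at most a proportion $4C/d$
of $\Omega$. By Theorem \ref{ls}, $H$ is a Cameron group, and $r=1$ because $H$ is
almost simple. Now apply Lemma \ref{cameron}.
\end{proof}

\subsection{The action of the alternating group}

\begin{propo}\label{natural}
{\sl The normal subgroup $L=[N,N]$ of $G$ is isomorphic to $\AAA_n$. Moreover,
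$V|_L$ is a multiple of the deleted permutation module, and $(n-1)^2>d$.}
\end{propo}

\begin{proof}
1) The group $L$ is a perfect central extension of $T$. By Lemma \ref{isalt} and
(\ref{three}), there is a $3$-cycle $t\in T$ such that $[t,\sigma]$ is a
$3$-cycle. So by Lemma \ref{comm}, $\ell\leq4C$ on the $3$-cycles of $T$. A double
transposition is a commutator of two $3$-cycles, so it has $\ell\leq16C<2d$. If
$L$ were $2\AAA_n$, then by Theorem \ref{alt}(i) a lift of a double transposition
would be conjugate to its negative, and would have $\ell=2d$. Hence
$L\cong\AAA_n$.

2) Now regard $t$ as an element of $L$. As $[t,g]$ is conjugate to $t$, which has
order $3$, Lemma \ref{comm} gives
$$3\rank(t-1)=\|t-1\|^2=\|[t,g]-1\|^2\leq3C.$$
The group $L$ fixes no nonzero vector and is generated by at most $n/2$
conjugates of $t$. Therefore $d\leq nC/2$. By $(\star)$, it follows that $n>60$
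and $d^2\leq n^2C^2/4<4n^2d$, so $d<4n^2$.

3) Write $V|_L=W\otimes U$, where $L$ is irreducible on $W$ and trivial on $U$,
and put $u=\dim(U)$. Then $W$ is nontrivial, and lies under an irreducible
character $\theta$ of $\SSS_n$ with
$$\theta(1)\leq2d<8n^2<n(n-1)(n-5)/6.$$
By Theorem \ref{alt}(ii) we may take $\theta$ to be one of the characters
(\ref{values}), afforded by a representation $\Phi$ of $\SSS_n$ on $W$ which
extends that of $L$. If $h\in G$ induces $\tau\in\SSS_n$ on $L$, then Schur's
Lemma gives
\begin{equation}\label{tensor}
 h=\Phi(\tau)\otimes B\qquad\mbox{for some }B\in GL(U).
\end{equation}
The eigenvalues of $B$ have modulus $1$. Taking $h=g$, we obtain
\begin{equation}\label{lower}
 C\geq2u\left(\theta(1)-|\theta(\sigma)|\right).
\end{equation}

4) The number $f$ of letters fixed by $\sigma$ satisfies $3\leq f\leq n-2$.
Suppose that $\theta$ is the second or third character in (\ref{values}). Then
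$n(n-3)/2\leq\theta(1)<n^2/2$, and
$$|\theta(\sigma)|\leq\frac{(f-1)(f-2)}2+\frac{n-f}2\leq\frac{(n-3)(n-4)}2+1.$$
So (\ref{lower}) gives $C\geq2u(2n-7)>3un$. Hence $C^2/16>un^2/2>d$, contrary to
$(\star)$.

Thus $W$ is the deleted permutation module, and (\ref{lower}) gives $C\geq4u$. By
$(\star)$ we have $u^2<d$, and so $(n-1)^2=d^2/u^2>d$.
\end{proof}

\subsection{Completion of the proof}
Suppose that $\bG$ has two different minimal normal subgroups. Proposition
\ref{natural} then gives a subgroup $\AAA_n\times\AAA_{n'}$ of $G$ whose
irreducible constituents on $V$ have dimension $(n-1)(n'-1)>d$, which is absurd.
So $T$ is the only one. Hence $C_{\bG}(T)=1$ and $\AAA_n\leq\bG\leq\SSS_n$. Thus
$Z\times L$ has index at most $2$ in $G$, and $G=\langle Z,L,h\rangle$ for some
$h$. If $v$ is an eigenvector of the operator $B$ in (\ref{tensor}), then
$W\otimes v$ is $G$-invariant. Therefore $V|_L\cong W$, and conclusion (ii) holds.
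\hfill$\Box$

\section{Minimal degrees without the classification}

In place of Theorem \ref{ls} we now use the following elementary bounds. Let $H$
be a primitive group of degree $n$ not containing $\AAA_n$. Then each non-identity
element of $H$ moves at least $n/4-1$ points if $H$ is doubly transitive
\cite{Bo}, and at least $(\sqrt n-1)/2$ points otherwise \cite{Ba1}; see also
\cite[Chapter 5]{DM}. In particular, {\sl a primitive group of degree $n>289$,
with a non-identity element moving at most $8$ points, contains $\AAA_n$.}

\subsection{Simple groups with a large character ratio}
For a finite non-abelian simple group $T$, put
$$\delta(T)=\min\left\{1-\frac{\RE\chi(g)}{\chi(1)}\ \Big|\
 1_T\neq\chi\in\operatorname{Irr}(T),\ 1\neq g\in T\right\}>0.$$
Both parts of this minimum will be used. Minimality in $g$ makes most pairs in a
conjugacy class commute, and minimality in $\chi$ gives a spectral gap for the
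action on that class.

\begin{propo}\label{gap}
{\sl If $\delta(T)\leq10^{-5}$, then $T\cong\AAA_n$ for some $n>289$.}
\end{propo}

\begin{proof}
Let $\delta=\delta(T)$ be attained at $(\chi,x)$. Let $X$ be the conjugacy class
of $x$, and let $\nu$ be the uniform probability measure on $X$. For $a\in X$, let
$M(a)$ be the set of elements of $X$ not commuting with $a$. Then $p=\nu(M(a))>0$
does not depend on $a$.

1) In a unitary representation affording $\chi$, we have
$\|g-1\|^2\geq2\chi(1)\delta$ for all $g\neq1$, with equality for $g=x$. Lemma
\ref{average}, with $A=B=x-1$, gives
$p\cdot2\chi(1)\delta\leq16\chi(1)\delta^2$. Thus $p\leq8\delta$.

2) Let $T$ act on $X$ by conjugation. The average of the elements of $X$ acts on
each nontrivial irreducible constituent of the permutation module as a scalar with
real part at most $1-\delta$. Apply this to $1_S-\nu(S)$, where $S\subseteq X$.
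For independent uniformly random $a,y\in X$, we get
\begin{equation}\label{expand}
 \operatorname{Prob}(a\in S,\ a^y\notin S)\geq\delta\,\nu(S)(1-\nu(S)).
\end{equation}
Now let $b\in X$, and let $S$ be an orbit of $C_T(b)$. If $a\in S$ and
$a^y\notin S$, then $y$ commutes with neither $a$ nor $b$. Also,
$\nu(M(a)\cap M(b))$ is the same for all $a\in S$. So (\ref{expand}) gives
\begin{equation}\label{overlap}
 \nu(M(a)\cap M(b))\geq\delta(1-\nu(S))\qquad(a\in S).
\end{equation}
Let $1-q$ be the largest measure of an orbit of $C_T(b)$. Averaging
(\ref{overlap}) over all $a\in X$ gives $p^2\geq\delta q$. Hence
$q\leq64\delta\leq0.00064$.

3) It follows that one orbit of $T$ contains a proportion $1-q>1/2$ of
$X\times X$. This orbit must be symmetric, and it is not the diagonal. Call its
pairs {\it distant}, and all other pairs {\it close}. Let $\Gamma(a)$ be the set
of elements close to $a$, so that $a\in\Gamma(a)$ and $\nu(\Gamma(a))=q$. As
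$p<1-q$, distant pairs commute, and so $p\leq q$. By (\ref{overlap}),
\begin{equation}\label{close}
 \nu(M(a)\cap M(b))\geq\delta(1-q)>0.12\,p\qquad\mbox{if $a,b$ are close.}
\end{equation}
The functions $\nu(M(a)\cap M(b))$ and $\nu(\Gamma(a)\cap\Gamma(b))$ have means
$p^2$ and $q^2$ on $X\times X$, and they are constant on distant pairs. As
$q/(1-q)<0.001$, we get
\begin{equation}\label{distant}
 \nu(M(a)\cap M(b))\leq0.001\,p,\qquad\nu(\Gamma(a)\cap\Gamma(b))\leq0.001\,q
\end{equation}
if $a,b$ are distant.

We shall twice use the following case of inclusion--exclusion, where $w>0$. If
nine sets have measure at least $0.119\,w$, and any two of them meet in measure at
most $0.001\,w$, then their union has measure at least
\begin{equation}\label{nine}
 (9\cdot0.119-36\cdot0.001)\,w>w.
\end{equation}

4) A {\it clique} is a subset of $X$ whose elements are pairwise close. We claim
that some clique has measure at least $0.12\,q$. Fix $b\in X$, and choose pairwise
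distant $a_1,\ldots,a_j\in\Gamma(b)$ with $j$ as large as possible. The sets
$M(a_i)\cap M(b)$ lie in $M(b)$, so (\ref{close})--(\ref{nine}), with $w=p$, show
that $j\leq8$. Each element of $\Gamma(b)$ is close to some $a_i$. By
(\ref{distant}), those close to more than one have measure at most $0.028\,q$. So
for some $i$, the elements of $\Gamma(b)$ which are close to $a_i$ and to none of
the others have measure at least $0.972\,q/8>0.12\,q$. They form a clique, since
otherwise two of them could replace $a_i$ and increase $j$.

5) Extend this clique to a maximal one, and let $\Omega$ be the $T$-orbit of the
latter. A clique is a proper subset of $X$, so $|\Omega|>1$. If $K\neq K'$ are in
$\Omega$, then by maximality there are distant elements $a\in K$ and $a'\in K'$.
As $K\cap K'\subseteq\Gamma(a)\cap\Gamma(a')$, we have
$\nu(K\cap K')\leq0.001\,q$.

Suppose that $x$ moves $K\in\Omega$. The elements of $K$ which commute with $x$
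lie in $K\cap K^x$, so $\nu(K\cap M(x))\geq0.119\,q$. But $\nu(M(x))=p\leq q$. By
(\ref{nine}) with $w=q$, the element $x$ moves at most $8$ members of $\Omega$.
Passing to a system of maximal blocks, we obtain a primitive action of $T$, of
some degree $n>1$, in which $x$ moves at most $8$ points. It is faithful, as $T$
is simple.

6) Since $X$ generates $T$, some $\log_2|T|$ or fewer elements of $X$ do so. Each
element of $X$ fails to commute with one of them, whence $p\log_2|T|\geq1$. So
$n\log_2n\geq\log_2|T|\geq1/(8\delta)\geq12500$, and $n>289$. The bounds of
Bochert and Babai now give $T\cong\AAA_n$.
\end{proof}

\subsection{Proof of Theorem \ref{free}}
Write $\mu(h)$ for the proportion of $\Omega$ moved by $h\in H$, and put
$\epsilon=10^{-6}$. Note that $\mu([h,h'])\leq2\min\{\mu(h),\mu(h')\}$. Also, a
non-identity element with a fixed point centralizes no transitive subgroup.

Let $N$ be a minimal normal subgroup of $H$. It is transitive, so by taking a
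commutator we find $1\neq y\in N$ with $\mu(y)<2\epsilon$. The normal subgroup
$C_H(N)$ is centralized by $y$, so it is intransitive and hence trivial. Thus
$N=T_1\times\ldots\times T_r$, with non-abelian simple factors which $H$ permutes
transitively, and $H\leq\Aut(N)$. Another commutator gives an element $z\neq1$ of
some factor, say $T_1$, with $\mu(z)<4\epsilon$.

As $N$ is transitive, no $T_i$ fixes a point. So the nontrivial constituents of
the permutation character $\pi$ of $T_1$ have total degree at least $|\Omega|/2$,
and
$$\mu(z)|\Omega|=\pi(1)-\pi(z)\geq\delta(T_1)|\Omega|/2.$$
Hence $\delta(T_1)<8\epsilon$. By Proposition \ref{gap}, $N=\AAA_n^r$ with
$n>289$, and $H\leq\SSS_n\wr\SSS_r$.

It remains to identify $\Omega$. The commutator of $z$ with a suitable $3$-cycle
of $T_1$ is nontrivial and moves at most six letters. By (\ref{three}), one more
commutator gives a $3$-cycle. So $\mu<16\epsilon$ on the $3$-cycles of every
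$T_i$. Since $N$ is transitive, each $\omega\in\Omega$ is therefore fixed by more
than half of the $3$-cycles of $T_i$. The $3$-cycles which fix $\omega$ generate a
proper subgroup of $T_i$, which must be intransitive on the letters. It has an
orbit of length greater than $n/2$, as otherwise it would contain at most a
quarter of all $3$-cycles. Let $S_i(\omega)$ be the complement of this orbit, so
that $0<|S_i(\omega)|<n/2$.

The map $\omega\mapsto(S_1(\omega),\ldots,S_r(\omega))$ is $H$-equivariant. Its
image is an $H$-invariant orbit of $N$, and so consists of all $r$-tuples of
$k$-subsets for some $k$ with $0<k<n/2$. By primitivity the map is injective.
\hfill$\Box$

\subsection{Proof of Corollary \ref{large}}
The classification enters \S3 only through Theorem \ref{ls}, in \S\ref{impr} and
in Lemma \ref{isalt}. In both places the theorem is applied to an element moving
at most a proportion $4C/d$ of the points. By $(\star)$,
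$$4C/d<\min\{16/\sqrt d,\ 64/C\}.$$
This is less than $10^{-6}$ if $d\geq10^{15}$ or $C\geq10^8$, and then Theorem
\ref{free} can be used instead. \hfill$\Box$

\end{document}
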